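\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\newterm}{\textsf}
\newcommand{\Db}{\op{D}^{\op{b}}}
\newcommand{\CF}{\op{CF}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\numberwithin{equation}{section}

\title[Atoms of $K$-equivalent varieties]{Atoms and twisted Hodge numbers of $K$-equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the big quantum cohomologies of two $K$-equivalent smooth projective varieties consist of the same atoms, with no hypothesis on the dimension, the canonical class, or the exceptional locus. We also show that the two varieties have equal twisted Hodge numbers, the same first-order deformations, and, up to torsion, the same class in the Grothendieck group of dg categories.
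\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Two smooth projective complex varieties $X$ and $X'$ are \newterm{$K$-equivalent} if there are birational morphisms
\begin{equation}\label{eq: roof}
X \overset{f}{\longleftarrow} W \overset{g}{\longrightarrow} X'
\end{equation}
from a smooth projective variety $W$ with $f^*\omega_X \cong g^*\omega_{X'}$. Three conjectures describe what such a pair should share. Ruan and Wang predict that the quantum cohomologies agree after analytic continuation \cite{Rua99, Wan02}. Wang predicts that the local moduli spaces are canonically isomorphic \cite{Wan02}. Bondal, Orlov, and Kawamata predict that the derived categories are equivalent \cite{BO95, Kaw02}.

The birational map does not, by itself, identify the cohomology groups that appear in these predictions. This is visible in the simplest case.

\begin{example}\label{ex: flop}
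Let $X$ be the blowup of $\PP^3$ at two points, and let $X'$ be the flop of the line through them. Choose an ample line bundle $L'$ on $X'$ and let $L$ be its transform on $X$. Then $L$ has negative degree on the line, and
\[
H^1(X, L^{m}) \neq 0, \qquad H^1(X', L'^{\,m}) = 0 \qquad (m \gg 0).
\]
\end{example}

Thus two bundles may agree outside codimension two and have different $H^1$. The tangent bundles of $K$-equivalent varieties agree in just this way, and their pullbacks to $W$ generally differ. Nevertheless, the conjectures require them to have the same first cohomology. We prove the following.

\begin{theorem}\label{thm: intro}
Let $X$ and $X'$ be $K$-equivalent smooth projective complex varieties.
\begin{enumerate}
\item The big quantum cohomologies of $X$ and $X'$ have the same atoms, in the sense of \cite{KKPY25}, with the same multiplicities. In particular, one is generically semisimple if and only if the other is.
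\item For all integers $p$, $q$, and $k$,
\[
h^q(X, \Omega^p_X \otimes \omega_X^{k}) = h^q(X', \Omega^p_{X'} \otimes \omega_{X'}^{k}).
\]
In particular, $\dim \op{HH}^i(X) = \dim \op{HH}^i(X')$ for all $i$.
\item The birational map induces a canonical isomorphism $H^1(X, T_X) \cong H^1(X', T_{X'})$.
\item The difference $[\Db(X)] - [\Db(X')]$ is torsion in the Grothendieck group of pretriangulated categories of \cite{BLL04}.
\end{enumerate}
\end{theorem}

Part (1) establishes the Ruan--Wang prediction in genus zero when analytic continuation is understood atom by atom, in the non-archimedean sense of \cite{KKPY25}. It falls short of the complex analytic form of the conjecture, since it gives neither convergence over $\C$ nor a correspondence realizing the identification. Part (3) is Wang's conjecture on moduli to first order only. Parts (2) and (4) are predicted by the derived equivalence conjecture, which we do not prove.

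Most work on these conjectures proceeds one flop at a time. Quantum cohomology was treated by Li and Ruan for threefolds \cite{LR01}, by Lee, Lin, and Wang for simple ordinary flops \cite{LLW10}, and by Coates, Iritani, and Jiang for crepant wall-crossings of toric complete intersections \cite{CIJ18}. Derived equivalence for threefolds is due to Bridgeland and Kawamata \cite{Bri02, Kaw02}. There are limits to this approach, as Fujino and Sato have found smooth minimal fourfolds that cannot be joined by elementary flops through smooth projective varieties \cite{FS26}. Results that avoid flops include Batyrev's theorem on Betti numbers \cite{Bat99} and McLean's theorem on small quantum products \cite{McL20}, both for Calabi--Yau varieties, the invariance of elliptic genera \cite{BL03, Wan03}, and the invariance of integral cohomology groups \cite{SS26}. To our knowledge, the statements of Theorem~\ref{thm: intro} have not appeared for arbitrary $K$-equivalences.

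Our main tool requires some notation. Let $\LL$ be a variable. For $b \geq 0$, set
\[
[b] := 1 + \LL + \dots + \LL^{b-1} \in \Z[\LL],
\]
so that $[0] = 0$. A \newterm{pair} $(Y, F)$ consists of a smooth projective scheme $Y$, possibly disconnected or empty, and a vector bundle $F$ on $Y$. When the morphism is clear, we write $F$ for any pullback of $F$.

\begin{definition}\label{defn: additive}
An \newterm{additive invariant} with values in a $\Z[\LL]$-module $A$ is a function $\Phi$ from isomorphism classes of pairs to $A$ such that
\begin{enumerate}
\item[(a)] $\Phi$ takes disjoint unions to sums,
\item[(b)] $\Phi(\PP(V), F) = [r]\, \Phi(Y, F)$ for every vector bundle $V$ of rank $r$ on $Y$, and
\item[(c)] $\Phi(\op{Bl}_Z Y, F) = \Phi(Y, F) + ([c] - 1)\, \Phi(Z, F)$ for every smooth closed subscheme $Z \subset Y$ of pure codimension $c$.
\end{enumerate}
\end{definition}

\begin{theorem}[Theorem~\ref{thm: main}]\label{thm: intro main}
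In the situation of \eqref{eq: roof}, let $F$ and $F'$ be vector bundles on $X$ and $X'$ with $f^*F \cong g^*F'$. For every additive invariant $\Phi$, the element $\Phi(X, F) - \Phi(X', F')$ is annihilated by a product of polynomials $[b]$ with $b \geq 1$.
\end{theorem}

The proof adapts a known method. We use Batyrev's formula for stringy invariants \cite{Bat98} and check its independence of the resolution by weak factorization, as in \cite{BL03, Wan03, Alu05}. Without the bundles $F$ and $F'$, the theorem also follows from those ideas and Bittner's presentation of the Grothendieck ring of varieties \cite{Bit04}. Two features of this formulation give the applications. No completion is taken, so we may set $\LL = 1$, which is the value relevant to quantum cohomology and to derived categories. Moreover, $F$ and $F'$ need not come from a common contraction of $X$ and $X'$, so we may take them to be powers of the canonical bundles.

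Section~\ref{sec: main} contains the proof of Theorem~\ref{thm: intro main}. In Subsection~\ref{sec: Hodge}, we apply it to twisted Hodge numbers. Subsection~\ref{sec: deformations} identifies first-order deformations by a separate argument with trace maps. We consider semiorthogonal decompositions in Subsection~\ref{sec: categories}, and quantum cohomology in Subsection~\ref{sec: atoms}, where the proof of Theorem~\ref{thm: intro} is completed.

\section{Additive Invariants under $K$-Equivalence}\label{sec: main}

\subsection{Background}

We work over $\C$. For a birational morphism $\pi : Y \to X$ of smooth projective varieties, let $K_{Y/X}$ be the divisor of zeros of the Jacobian of $\pi$. It is effective, and $\pi$ restricts to an isomorphism from the complement of its support onto an open subset of $X$ whose complement has codimension at least two.

\begin{proposition}\label{prop: Jacobian}
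For a $K$-equivalence \eqref{eq: roof}, we have $K_{W/X} = K_{W/X'}$ as divisors.
\end{proposition}

\begin{proof}
The two divisors are effective and linearly equivalent. Since $K_{W/X}$ is exceptional for $f$, we have $h^0(W, \cO(K_{W/X})) = 1$.
\end{proof}

Let $D$ be a simple normal crossings divisor on $Y$. A smooth subvariety $Z \subset Y$ has \newterm{normal crossings with $D$} if, at every point of $Z$, there are local coordinates in which the components of $D$ are coordinate hyperplanes and $Z$ is a coordinate subspace. We use the following form of weak factorization.

\begin{theorem}[Abramovich--Karu--Matsuki--W{\l}odarczyk]\label{thm: factorization}
Let $Y$ and $Y'$ be smooth projective varieties containing the same dense open subset $U$, and assume that both complements are simple normal crossings divisors. Then there are smooth projective compactifications
\[
Y = Y_0,\ Y_1,\ \dots,\ Y_l = Y'
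\]
of $U$ with the following properties.
\begin{enumerate}
\item Each $Y_i \setminus U$ is a simple normal crossings divisor.
\item Of any two consecutive varieties, one is the blowup of the other along a smooth connected center that lies in the complement of $U$ and has normal crossings with it.
\item For each $i$, the identity of $U$ extends to a morphism $Y_i \to Y$ or to a morphism $Y_i \to Y'$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Theorems 0.1.1 and 0.3.1 of \cite{AKMW02}.
\end{proof}

\subsection{Blowups and Discrepancies}

Fix an additive invariant $\Phi$ with values in $A$. Let $S \subset \Z[\LL]$ be the multiplicative set generated by the polynomials $[b]$ with $b \geq 1$. All computations in this subsection take place in $S^{-1}A$. Our aim is to recover $\Phi(X, F)$ from a resolution of $X$ and its discrepancies.

\begin{definition}
Let $(X, F)$ be a pair with $X$ connected. A \newterm{model} of $X$ is a birational morphism $Y \to X$ from a smooth projective variety, together with a simple normal crossings divisor $D = \bigcup_{i \in \Lambda} D_i$ containing the support of $K_{Y/X}$. Write
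\[
K_{Y/X} = \sum_{i \in \Lambda} a_i D_i, \qquad t_i := \frac{1}{[a_i + 1]} - 1.
\]
For $I \subseteq \Lambda$, set $D_I := \bigcap_{i \in I} D_i$ and $t_I := \prod_{i \in I} t_i$, with $D_\emptyset = Y$ and $t_\emptyset = 1$. The \newterm{stringy value} of the model is
\begin{equation}\label{eq: stringy}
\Phi_{\op{st}}(Y) := \sum_{I \subseteq \Lambda} t_I\, \Phi(D_I, F) \in S^{-1}A.
\end{equation}
\end{definition}

If $a_i = 0$, then $t_i = 0$. Hence $\Phi_{\op{st}}(Y)$ depends only on $Y$, the divisor $K_{Y/X}$, and the pullback of $F$.

\begin{proposition}\label{prop: one blowup}
Let $(Y, D)$ be a model of $X$, and let $Z \subsetneq Y$ be a smooth connected subvariety having normal crossings with $D$. Give $\widetilde Y := \op{Bl}_Z Y$ the divisor formed by the exceptional divisor $E$ and the strict transforms of the $D_i$. Then
\[
\Phi_{\op{st}}(\widetilde Y) = \Phi_{\op{st}}(Y).
\]
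\end{proposition}

\begin{proof}
We may assume that the codimension $c$ of $Z$ is at least two. Let $J \subseteq \Lambda$ be the set of indices with $Z \subset D_i$. The strict transform $\widetilde D_i$ has multiplicity $a_i$ in $K_{\widetilde Y/X}$, while $E$ has multiplicity $b - 1$, where
\[
b := c + \sum_{i \in J} a_i.
\]

Write a subset of $\Lambda$ as $I = I' \sqcup I''$ with $I' \subseteq J$ and $I'' \cap J = \emptyset$. By the normal crossings hypothesis,
\[
Z \cap D_I = Z \cap D_{I''} =: Z_{I''}
\]
is smooth of pure codimension $c - |I'|$ in $D_I$, or empty. The intersection $\widetilde D_I$ of the strict transforms is the blowup of $D_I$ along $Z_{I''}$, and $\widetilde D_I \cap E$ is its exceptional divisor. Therefore
\begin{align*}
\Phi(\widetilde D_I, F) &= \Phi(D_I, F) + \bigl([c - |I'|] - 1\bigr)\, \Phi(Z_{I''}, F), \\
\Phi(\widetilde D_I \cap E, F) &= [c - |I'|]\, \Phi(Z_{I''}, F).
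\end{align*}
These formulas remain valid when $c = |I'|$. In that case $Z_{I''}$ is a union of components of $D_I$, the blowup removes them, and we apply Definition~\ref{defn: additive}(a).

The weight attached to $E$ is $1/[b] - 1$. Substituting into \eqref{eq: stringy}, we obtain
\[
\Phi_{\op{st}}(\widetilde Y) - \Phi_{\op{st}}(Y) = C \sum_{I'' \subseteq \Lambda \setminus J} t_{I''}\, \Phi(Z_{I''}, F),
\]
where
\[
C := \sum_{I' \subseteq J} t_{I'} \left( \frac{[c - |I'|]}{[b]} - 1 \right) \in S^{-1}\Z[\LL].
\]
It remains to show that $C = 0$, and this can be checked in $\Q(\LL)$. Put $P := \prod_{i \in J} [a_i + 1]^{-1}$. We have
\[
1 + t_i = \frac{1}{[a_i + 1]}, \qquad 1 + \frac{t_i}{\LL} = \frac{(\LL - 1)[a_i + 1] + 1}{\LL\, [a_i + 1]} = \frac{\LL^{a_i}}{[a_i + 1]}.
\]
Taking products over $J$ gives
\[
\sum_{I' \subseteq J} t_{I'} = P, \qquad \sum_{I' \subseteq J} t_{I'}\, \LL^{c - |I'|} = \LL^{b} P.
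\]
Subtracting the first identity from the second and dividing by $\LL - 1$ yields $\sum_{I'} t_{I'}\, [c - |I'|] = [b]\, P$. Hence $C = P - P = 0$.
\end{proof}

\begin{proposition}\label{prop: independence}
For every model $(Y, D)$ of $X$, we have $\Phi_{\op{st}}(Y) = \Phi(X, F)$ in $S^{-1}A$.
\end{proposition}

\begin{proof}
The morphism $Y \to X$ identifies $U := Y \setminus D$ with an open subset of $X$. By Hironaka's principalization theorem, there is a sequence of blowups $\widetilde X \to X$ after which the complement of $U$ is a simple normal crossings divisor. The centers are smooth, avoid $U$, and have normal crossings with the exceptional divisors already created. The trivial model $(X, \emptyset)$ has stringy value $\Phi(X, F)$, so Proposition~\ref{prop: one blowup} gives $\Phi_{\op{st}}(\widetilde X) = \Phi(X, F)$.

Now apply Theorem~\ref{thm: factorization} to $Y$ and $\widetilde X$. Each intermediate variety $Y_i$ maps to $Y$ or to $\widetilde X$, and hence to $X$. This morphism is the identity on $U$, so $(Y_i, Y_i \setminus U)$ is a model of $X$ and every blowup in the factorization is a morphism over $X$. By Proposition~\ref{prop: one blowup}, all of these models have the same stringy value.
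\end{proof}

\begin{theorem}\label{thm: main}
Consider a $K$-equivalence \eqref{eq: roof}, and let $F$ and $F'$ be vector bundles on $X$ and $X'$ with $f^*F \cong g^*F'$. For every additive invariant $\Phi$, there is an element $s \in S$ with
\[
s \cdot \bigl( \Phi(X, F) - \Phi(X', F') \bigr) = 0.
\]
\end{theorem}

\begin{proof}
After blowing up $W$, we may assume that the support $D$ of $K_{W/X}$ has simple normal crossings. By Proposition~\ref{prop: Jacobian}, $(W, D)$ is a model of both $X$ and $X'$, with the same multiplicities $a_i$. Since $f^*F \cong g^*F'$, the two sums \eqref{eq: stringy} agree term by term. Proposition~\ref{prop: independence} now gives $\Phi(X, F) = \Phi(X', F')$ in $S^{-1}A$.
\end{proof}

\begin{corollary}\label{cor: ungraded}
Let $\Phi$ be an invariant of smooth projective schemes with values in an abelian group $A$. Suppose that $\Phi$ takes disjoint unions to sums and that
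\[
\Phi(\PP(V)) = r\, \Phi(Y), \qquad \Phi(\op{Bl}_Z Y) = \Phi(Y) + (c - 1)\, \Phi(Z),
\]
with $V$ and $Z$ as in Definition~\ref{defn: additive}. If $X$ and $X'$ are $K$-equivalent, then $\Phi(X) - \Phi(X')$ is torsion.
\end{corollary}

\begin{proof}
Let $\LL$ act on $A$ as the identity and ignore the vector bundles. Then $[b]$ acts as the integer $b$, so every element of $S$ acts as a positive integer.
\end{proof}

\begin{remark}
Motivic integration compares $X$ and $X'$ in a ring completed with respect to $\LL^{-1}$. There $\LL - 1$ is a unit, so that comparison gives no information about the invariants of Corollary~\ref{cor: ungraded}.
\end{remark}

\section{Applications and Examples}

\subsection{Twisted Hodge Numbers}\label{sec: Hodge}

\begin{proposition}\label{prop: Hodge formulas}
Let $(Y, F)$ be a pair. With $V$ and $Z$ as in Definition~\ref{defn: additive}, there are isomorphisms
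\begin{align*}
H^q(\PP(V), \Omega^p \otimes F) &\cong \bigoplus_{i=0}^{r-1} H^{q-i}(Y, \Omega^{p-i} \otimes F), \\
H^q(\op{Bl}_Z Y, \Omega^p \otimes F) &\cong H^q(Y, \Omega^p \otimes F) \oplus \bigoplus_{i=1}^{c-1} H^{q-i}(Z, \Omega^{p-i} \otimes F),
\end{align*}
the second for $c \geq 1$.
\end{proposition}

\begin{proof}
These are the projective bundle and blowup formulas for bundle-valued Dolbeault cohomology; see \cite{RYY20}.
\end{proof}

\begin{corollary}\label{cor: twisted Hodge}
Consider a $K$-equivalence \eqref{eq: roof} and vector bundles with $f^*F \cong g^*F'$. Then
\[
h^q(X, \Omega_X^p \otimes F) = h^q(X', \Omega_{X'}^p \otimes F') \qquad \text{for all } p, q.
\]
\end{corollary}

\begin{proof}
Let $\LL$ act on $\Z[u, v]$ as multiplication by $uv$. By Proposition~\ref{prop: Hodge formulas},
\[
\Phi(Y, F) := \sum_{p, q} h^q(Y, \Omega^p_Y \otimes F)\, u^p v^q
\]
is an additive invariant. Since $\Z[u, v]$ is a domain, the elements of $S$ act injectively, and Theorem~\ref{thm: main} gives the equality.
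\end{proof}

\begin{corollary}\label{cor: Hochschild}
If $X$ and $X'$ are $K$-equivalent, then $h^q(X, \bigwedge^p T_X) = h^q(X', \bigwedge^p T_{X'})$ for all $p$ and $q$. Consequently, $\op{HH}^*(X)$ and $\op{HH}^*(X')$ are isomorphic as graded vector spaces.
\end{corollary}

\begin{proof}
Let $n = \dim X$. Since $\bigwedge^p T_X \cong \Omega_X^{n-p} \otimes \omega_X^{-1}$, the first statement is Corollary~\ref{cor: twisted Hodge} for the anticanonical bundles. The second follows from the Hochschild--Kostant--Rosenberg isomorphism $\op{HH}^i(X) \cong \bigoplus_{p+q=i} H^q(X, \bigwedge^p T_X)$ \cite{Swa96}.
\end{proof}

\begin{remark}
By Example~\ref{ex: flop}, the hypothesis $f^*F \cong g^*F'$ cannot be weakened to an isomorphism outside codimension two.
\end{remark}

\subsection{First-Order Deformations}\label{sec: deformations}

Corollary~\ref{cor: twisted Hodge} only compares dimensions. In cohomological degree one we can identify the groups themselves. Let $U \subset W$ be the complement of the support of $K_{W/X}$. By Proposition~\ref{prop: Jacobian}, we may regard $U$ as an open subset of both $X$ and $X'$, and both complements have codimension at least two.

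\begin{proposition}\label{prop: same image}
Fix an isomorphism $f^*F \cong g^*F'$ and use it to identify $F|_U$ with $F'|_U$. Then the restriction maps
\[
H^q(X, \Omega^p_X \otimes F) \longrightarrow H^q(U, \Omega_U^p \otimes F) \longleftarrow H^q(X', \Omega^p_{X'} \otimes F')
\]
have the same image. For $q \leq 1$, both are injective.
\end{proposition}

\begin{proof}
Pullback of forms gives a map $\Omega^p_X \to Rf_*\Omega^p_W$. Applying Grothendieck duality to the pullback of $(n-p)$-forms gives a trace map $Rf_*\Omega^p_W \to \Omega^p_X$. Both restrict to the identity over $U$. Tensoring with $F$ and taking cohomology, we obtain maps in both directions between $H^q(X, \Omega_X^p \otimes F)$ and $H^q(W, \Omega_W^p \otimes f^*F)$ that commute with restriction to $U$. These two groups therefore have the same image in $H^q(U, \Omega_U^p \otimes F)$. The same argument applies to $g$, which proves the first claim.

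For the second, local cohomology of a vector bundle along a closed subset of codimension at least two vanishes in degrees zero and one.
\end{proof}

\begin{corollary}\label{cor: deformations}
A first-order deformation of $U$ extends to $X$ if and only if it extends to $X'$, and this defines an isomorphism
\[
H^1(X, T_X) \cong H^1(X', T_{X'}).
\]
Moreover, if $H^2(X, T_X) = 0$, then the Kuranishi spaces of $X$ and $X'$ are smooth of the same dimension.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop: Jacobian}, $f^*\omega_X$ and $g^*\omega_{X'}$ are the same subsheaf of $\omega_W$. The resulting isomorphism is the identity over $U$. Apply Proposition~\ref{prop: same image} with $p = n - 1$, $q = 1$, and the anticanonical bundles. For the last statement, Corollary~\ref{cor: Hochschild} gives $H^2(X', T_{X'}) = 0$, so both varieties are unobstructed.
\end{proof}

\begin{remark}
The argument does not iterate to higher order, because $W$ need not deform along with $X$.
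\end{remark}

\subsection{Semiorthogonal Decompositions}\label{sec: categories}

Bondal, Larsen, and Lunts define a group $\mathcal{PT}$ generated by quasi-equivalence classes of pretriangulated dg categories, with a relation $[\mathcal C] = [\mathcal A] + [\mathcal B]$ for each semiorthogonal decomposition $\mathcal C = \langle \mathcal A, \mathcal B \rangle$ \cite{BLL04}.

\begin{corollary}\label{cor: PT}
If $X$ and $X'$ are $K$-equivalent, then there is an integer $N \geq 1$ such that
\[
N\, [\Db(X)] = N\, [\Db(X')] \quad \text{in } \mathcal{PT}.
\]
Equivalently, $[\Db(X \times \PP^{N-1})] = [\Db(X' \times \PP^{N-1})]$.
\end{corollary}

\begin{proof}
By Orlov's theorems \cite{Orl92}, $\Db(\PP(V))$ has a semiorthogonal decomposition into $r$ copies of $\Db(Y)$, and $\Db(\op{Bl}_Z Y)$ has one into $\Db(Y)$ and $c - 1$ copies of $\Db(Z)$. Hence Corollary~\ref{cor: ungraded} applies to $Y \mapsto [\Db(Y)]$.
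\end{proof}

\begin{remark}
The conjecture of \cite{Kaw02} also predicts a fully faithful functor when $f^*K_X \leq g^*K_{X'}$. That prediction has been disproved by Zhang and Zhang \cite{ZZ26}. Our results concern only the case of equality.
\end{remark}

\subsection{Quantum Cohomology}\label{sec: atoms}

We recall what we need from the theory of Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY25}. The big quantum connection of a smooth projective variety $Y$ is defined over a non-archimedean analytic base. Near a point where quantum multiplication by the Euler field has the largest possible number of eigenvalues, the connection splits into summands indexed by those eigenvalues.

An \newterm{atom} is an equivalence class of such summands. The equivalence relation is generated by analytic continuation along a connected component of the spectral cover, by disjoint unions, and by the decompositions of the quantum connections of blowups and projective bundles due to Iritani \cite{Iri23} and Iritani--Koto \cite{IK23}. Equivalent summands have the same rank. Restricting the base to Hodge classes gives the parallel notion of a \newterm{Hodge atom}.

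The \newterm{chemical formula} $\CF(Y)$ is the formal sum of the atoms of $Y$, with one term for each eigenvalue. It lies in the free abelian group on the set of atoms.

\begin{theorem}[Katzarkov--Kontsevich--Pantev--Yu]\label{thm: KKPY}
The chemical formula takes disjoint unions to sums and satisfies
\[
\CF(\PP(V)) = r\, \CF(Y), \qquad \CF(\op{Bl}_Z Y) = \CF(Y) + (c - 1)\, \CF(Z).
\]
The same holds for Hodge atoms.
\end{theorem}

\begin{proof}
See Section 5 of \cite{KKPY25}.
\end{proof}

\begin{corollary}\label{cor: atoms}
For every model $(Y, D)$ of a smooth projective variety $X$, with $K_{Y/X} = \sum a_i D_i$, we have
\begin{equation}\label{eq: CF}
\CF(X) = \sum_{I \subseteq \Lambda} (-1)^{|I|} \Bigl( \prod_{i \in I} \frac{a_i}{a_i + 1} \Bigr) \CF(D_I).
\end{equation}
If $X$ and $X'$ are $K$-equivalent, then $\CF(X) = \CF(X')$. Both statements also hold for Hodge atoms.
\end{corollary}

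\begin{proof}
By Theorem~\ref{thm: KKPY}, $\CF$ is an additive invariant on which $\LL$ acts as the identity. Then $t_i = -a_i/(a_i + 1)$, so \eqref{eq: CF} is Proposition~\ref{prop: independence}. The second statement follows from Corollary~\ref{cor: ungraded}, since a free abelian group has no torsion.
\end{proof}

\begin{example}
In Example~\ref{ex: flop}, let $W$ be the blowup of $X$ along the line, with exceptional divisor $E \cong \PP^1 \times \PP^1$ of discrepancy one. Write $\mathbf 1$ for the atom of a point. Then $\CF(W) = 10 \cdot \mathbf 1$ and $\CF(E) = 4 \cdot \mathbf 1$, and \eqref{eq: CF} gives
\[
\CF(X) = \CF(X') = \CF(W) - \tfrac12 \CF(E) = 8 \cdot \mathbf 1.
\]
The formula makes no reference to which ruling of $E$ is contracted.
\end{example}

\begin{corollary}\label{cor: semisimple}
Let $X$ and $X'$ be $K$-equivalent. At general points, quantum multiplication by the Euler field has the same number of eigenvalues for $X$ and for $X'$, with the same multiplicities. In particular, the big quantum cohomology of $X$ is generically semisimple if and only if that of $X'$ is.
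\end{corollary}

\begin{proof}
The multiplicities are the ranks of the atoms, so the first statement follows from Corollary~\ref{cor: atoms}. If all multiplicities are one, then the quantum algebra is semisimple. Conversely, near a semisimple point the eigenvalues of the Euler field form a system of local coordinates \cite[Lecture 3]{Dub96}, so they are distinct at a general point. Thus generic semisimplicity is equivalent to all atoms having rank one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: intro}]
Part (1) consists of Corollaries~\ref{cor: atoms} and~\ref{cor: semisimple}. Part (2) is Corollary~\ref{cor: twisted Hodge} with $F = \omega_X^k$ and $F' = \omega_{X'}^k$, together with Corollary~\ref{cor: Hochschild}. Parts (3) and (4) are Corollaries~\ref{cor: deformations} and~\ref{cor: PT}.
\end{proof}

\begin{remark}
For birational Calabi--Yau manifolds, the comparison of atoms is already in \cite{KKPY25}, where it is used to reprove the equality of Hodge numbers. Such a manifold has a single atom, which its holomorphic volume form distinguishes from the atoms of all blowup centers. For a general $K$-equivalence, the atoms of $X$ may also occur in the centers, and it is the discrepancies in \eqref{eq: CF} that determine their multiplicities.
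\end{remark}

\end{document}
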